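# THE ε-EXPANSION FOR SELF-AVOIDING POLYMERIZED NETWORKS BEYOND PERTURBATION THEORY

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ε-expansion of the size exponent ν of self-avoiding tethered manifolds is known to exist as a formal series. We prove its first order for actual Gibbs measures. The networks are self-similar trees of harmonic springs, of non-integer internal dimension $D$, embedded in $\mathbb R^d$ with $d\ge4$. All pairs of beads repel, and small hard cores are allowed. For weak repulsion and small $\epsilon=2D-d(2-D)/2$ we obtain $\nu=(2-D)/2+\epsilon/(d+\rho)+o(\epsilon)$, where $\rho>0$ is an explicit one-loop constant. For $d=4$ this is the value predicted by Kardar & Nelson and by Aronovitz & Lubensky, and it rules out Flory's formula. The proof uses an exact real-space renormalization group in which all weights stay positive.

## 1. What are polymerized fractal networks?

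A polymerized network is a system of beads and springs with frozen connectivity. Chains have internal dimension $D=1$ and membranes have $D=2$. The renormalization theory reviewed by David [1] expands about a critical line in the $(d,D)$ plane, and reaches non-integer $D$ by analytic continuation of Feynman integrals. A non-integer $D$ can also be realized by a real network, a polymeric fractal in the sense of Cates [2]. One can then ask whether the expansion describes the true Gibbs measure. We answer this for the following trees.

A *generator* is a finite tree with two marked leaves, its *terminals*, oriented away from the first one. The path joining the terminals is the *backbone*. Fix $d\ge4$ and a generator $G$ with backbone length $L\ge2$ and
$$M=L^{d/4}$$
edges. Examples are the two-edge path for $d=4$, the four-edge star for $d=8$, and any generator with $L=16$, $M=2^d$. Fix a second generator $G'$ with the same $L$ and with $\kappa M$ edges, $\kappa>1$.

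Let $N$ be a large integer and let $T_0$ be one edge. Obtain $T_j$ by replacing every edge of $G$ by a copy of $T_{j-1}$, using $G'$ in place of $G$ when $N$ divides $j$. Then $T_n$ has backbone length $L^n$ and $|T_n|\asymp L^{\alpha n}$ edges. We put
$$\alpha=\frac d4+\frac{\log\kappa}{N\log L},\qquad D=\frac{2\alpha}{1+\alpha},\qquad \mathcal L_n=|T_n|^{1/D}.$$
Here $D$ is the spectral dimension and $\mathcal L_n$ is the internal linear size. Without self-avoidance the network has size $L^{n/2}\asymp\mathcal L_n^{(2-D)/2}$, as a $D$-dimensional manifold does. The expansion parameter is
$$\epsilon=2D-d\,\frac{2-D}2=(2-D)\,\frac{2\log\kappa}{N\log L}.\tag{1}$$

## 2. An Edwards model on D-dimensional trees

Each edge $e$ carries a spring vector in $\mathbb R^d$, and a bead at the position $\vec r_e$ of its head. Let $\chi:\mathbb R^d\to[0,1]$ be rotation invariant and supported in the unit ball, and set $b=\int\chi>0$. The Gibbs measure $\mu$ is the law of independent standard Gaussian spring vectors, weighted by
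$$\prod_{\{e,e'\}}\big(1-\chi(\vec r_e-\vec r_{e'})\big)\tag{2}$$
and normalized. The indicator function of a small ball gives hard spheres. Put
$$R_n^2=|T_n|^{-2}\sum_{e,e'}\mathbb E_\mu|\vec r_e-\vec r_{e'}|^2,$$
and let $\nu^-$ and $\nu^+$ be the lower and upper limits of $\log R_n/\log\mathcal L_n$.

For manifolds, ν was computed at one loop by Kardar & Nelson [3] and Aronovitz & Lubensky [4]. David, Duplantier & Guitter proved renormalizability to all orders [1,5], and Wiese & David obtained the two-loop term [6]. These results concern formal series.

The closest nonperturbative result is that of Mitter & Scoppola [7]. They construct a non-Gaussian fixed point for a manifold that avoids one fixed impurity, a model with a local interaction and no self-avoidance. Mueller & Neuman bound the radius of self-repelling manifolds of integer dimension [8]. For chains, rigorous renormalization gives logarithmic corrections in four dimensions [9] and an ε-expansion for walks with long-range steps [10]. To our knowledge, an anomalous size exponent has not been derived for a network with local springs and contact repulsion near its critical line.

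The one-loop coefficients are the following sums. Let $T_j^0$ be built from $G$ alone. Let $\ell(a,a')$ be the number of edges strictly between two edges $a,a'$, and let $\ell_1(a,a')$ be the number of those on the backbone. Summing over edges of $T_j^0$, set
$$\Gamma_j=M^{-2j}\!\!\sum_{a,a',e,e'}\!\!\big(1+\ell(a,a')+\ell(e,e')\big)^{-d/2},\qquad
\Sigma_j=L^{-j}\sum_{a,a'}\frac{\ell_1(a,a')^2}{(1+\ell(a,a'))^{d/2+1}} .$$

**Lemma 1.** *There are $\Gamma,\Sigma>0$ such that $\Gamma_j=\Gamma j+O(1)$ and $\Sigma_j=\Sigma j+O(1)$.*

*Proof.* The degrees are bounded and $T_j^0$ has diameter $O(L^j)$. So a ball of radius $t\le L^j$ contains $\asymp t^{d/4}$ edges. Also, $O(L^jt^{d/2-1})$ pairs at distance of order $t$ lie within $O(t)$ of the backbone. Hence each dyadic scale $t$ contributes $O(1)$ to either sum.

The volume estimate shows that a range $[t,Ct]$, with $C$ large, contributes at least a positive constant to $\Gamma_j$. For $\Sigma_j$ the same follows from the pairs lying in two backbone copies of $T_i^0$ separated by one copy. Thus both sums are $\asymp j$.

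Split the sums for $T^0_{i+j}$ at distance $L^i$. Below $L^i$, the terms in which each pair lies in one copy of $T_i^0$ give the sums for $T^0_i$, up to $O(1)$. In the other terms a pair straddles a junction of copies, and these contribute $O(t/L^i)$ at scale $t$. Above $L^i$, replace each edge by the copy containing it. The error is $O(L^i/t)$ at scale $t$. Since $M^2=L^{d/2}$, the result is the sum for $T_j^0$, up to $O(1)$. Both sequences are therefore additive up to a bounded error, which gives the claim. ∎

**Theorem.** *Let $\rho=2\Gamma/\Sigma$. There is $b_0=b_0(d,G,G')>0$ with the following property. For every $\eta>0$ there is $N_0$ such that, for all $N\ge N_0$ and all $\chi$ with $0<b\le b_0$,*
$$\Big|\,\nu^\pm-\frac{2-D}2-\frac{\epsilon}{d+\rho}\,\Big|\le\eta\,\epsilon .\tag{3}$$

The coefficient does not depend on $\chi$ or $G'$. For $d=4$ the trees $T_j^0$ are paths, so $\Gamma=4\log L$, $\Sigma=2\log L$ and $\rho=4$. The correction is then $\epsilon/8$, the value of [3,4] at $D=1$, $d=4$. Flory's exponent $(D+2)/(d+2)$ would give $\epsilon/6$. The Gaussian variational exponent $2D/d$ would give $\epsilon/d$, which by (3) is too large for every $d$.

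## 3. An exact renormalization group for the non-local interaction

Adjacent parts of the network interact on all scales near their junction, so they are far from independent. We therefore keep the configuration near each junction as a variable, and decouple in the interior of the parts. Contraction toward rank-one kernels also underlies the tensor renormalization of Kennedy & Rychkov [11]; no result of theirs is used.

### Cells and junctions

Fix a large $\Lambda=L^{j_0}$ and take $N\ge j_0$. A *$k$-cell* is one of the copies of $T_{j_0k}$ that make up $T_n$. A $(k+1)$-cell consists of $M_k$ $k$-cells, of which $\Lambda$ lie on its backbone. Either $M_k=\Lambda^{d/4}$ and step $k$ is *regular*, or $M_k=\kappa\Lambda^{d/4}$ and it is *exceptional*.

Cells *touch* if they share a vertex; in particular a cell touches itself. The *type* of a terminal is its number of incoming and outgoing cells. Let $\mathcal P_0=\emptyset$, and let $\mathcal P_{k+1}$ be the set of pairs of beads whose $k$-cells touch. Let $\mu_k$ be the Gibbs measure in which only the pairs of $\mathcal P_k$ are kept in (2).

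A *representation at level $k$* consists of the following data.

- Each terminal $x$ of a $k$-cell has a *star*, a set of edges in the cells at $x$. The stars are disjoint. The spring vectors $u_x$ of the star have a probability law $\pi_x$.
- Each $k$-cell $B$, with terminals $x,y$, has a kernel $Q_B(u_x,u_y;\cdot)$ for its remaining spring vectors, of total mass $t_B\le1$.

We require $\mu_k\propto\prod\pi_x\prod Q_B$. The data must be $O(d)$-covariant and depend only on the types of the terminals involved. At level 0 the stars are empty and $Q_B$ is Gaussian.

Define a probability $P_k$ as follows. Sample the $u_x$ independently. Then, independently in each cell, sample from $Q_B/t_B$ with probability $t_B$, and otherwise call $B$ *defective*. Thus $\mu_k$ is $P_k$ conditioned on having no defect. The variables of $B$ are its two stars and what is sampled in $B$. Under $P_k$, **families of cells that do not touch are independent.**

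Let $X_B$ be the vector between the terminals of $B$, and let $Y_B$ be one plus its embedded diameter. If $B$ is defective, put $Y_B=1$ and let $X_B$ be an independent centered Gaussian of covariance $\Lambda\sigma_{k-1}^2 I$, with $\sigma_{k-1}$ as in (4) below. Relative positions of cells are obtained by adding the $X_B$ along the tree.

For two cells let $f(A,B)=1-\prod_{e\in A,e'\in B}(1-\chi(\vec r_e-\vec r_{e'}))$, with $f=0$ if either is defective. Take $A,A'$ in one copy of the system and $B,B'$ in an independent copy. For $\omega=(A,B)$ and $\omega'=(A',B')$ put
$$U(\omega)=\int f(A,B+z)\,dz,\qquad U_2(\omega,\omega')=\int f(A,B+z)f(A',B'+z)\,dz .$$
Let $X$ be the sum of $X_B$ over the $n_k$ backbone cells of $T_n$. Define
$$\sigma_k^2=\frac{\mathbb E_k|X|^2}{d\,n_k},\qquad v_k=\text{average over }\omega\text{ of }\mathbb E_kU(\omega),\qquad g_k=v_k\sigma_k^{-d}.\tag{4}$$
As in direct renormalization [12], the coupling $g_k$ is a dimensionless second virial coefficient.

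When working at level $k$ we write $g=g_k$, $v=v_k$, and use **units in which $\sigma_k=1$**. With $p=2d$, we shall propagate these bounds.

- **(H1)** $P_k(B\text{ defective})\le g^3$.
- **(H2)** Given the stars, $X_B$ has a density bounded by 2.
- **(H3)** $|d^{-1}\mathbb E\,X_B\cdot X_{B'}-\mathbf 1_{B=B'}|\le g^{1/4}$ and $|\mathbb EU(\omega)-v|\le g^{1/4}v$.
- **(H4)** $\|X_B\|_p\le K_1$, $\|Y_B\|_p\le K_2$ and $\|U(\omega)\|_3\le3v$.
- **(H5)** $\mathbb EU_2(\omega,\omega')\le K_3\,gv$ for $\omega\ne\omega'$.

They hold at level 0, where $g_0=b$. Constants never depend on $n,N,k$ or $\chi$. Those written $C_0$ depend only on $d,G,G'$.

By *smoothing* we mean integrating out, with (H2), the vector $X_B$ of a cell that enters only as a translation. For example, for non-touching cells, $\mathbb Ef(a,a')\le2\,\mathbb EU(a,a')\le 4g$. Similarly $\mathbb EU_2\le2\,\mathbb E[U(\omega)U(\omega')]\le18gv$, unless $A,A'$ touch and $B,B'$ touch.

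### A local limit estimate

We write δ for any bounded quantity that tends to zero, uniformly, as $\ell\to\infty$ and $g\to0$. Let $q_0$ be the standard Gaussian density.

**Lemma 2.** *Let $\mathcal J$ be a set of $\ell\ge1$ cells on one path, or on one path in each of two copies. Let $S=\sum_{\mathcal J}\pm X_B$. Let $\mathcal G$ be generated by other cells, which touch at most 20 cells of $\mathcal J$. The conditional density $q$ of $S/\sqrt\ell$ given $\mathcal G$ satisfies $\sup q\le C$ and $\big\|\sup|q-q_0|\big\|_3=\delta$. These bounds depend only on $d$ and $K_1$.*

*Proof.* For bounded ℓ use (H2). Otherwise choose at least $\ell/4$ cells of $\mathcal J$ that touch neither each other nor the conditioning cells. Let $\varphi_B$ be the characteristic function of $X_B$ given the stars. Then
$$\big|\mathbb E[e^{i\xi\cdot S}\mid\mathcal G]\big|\le\prod_{\rm chosen}\mathbb E|\varphi_B(\xi)| .$$

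With probability at least $1/2$, the conditional second moment of $X_B$ is at most $2K_1^2$. The difference of two conditional copies then has mass at least $1/2$ in a fixed ball. In that ball the set where $1-\cos\xi\cdot z\le c_0\min(|\xi|^2,1)$ has small volume if $c_0$ is small. By (H2) it follows that $\mathbb E|\varphi_B(\xi)|\le1-c_1\min(|\xi|^2,1)$. Plancherel's identity also gives $\int(\mathbb E|\varphi_B|)^2\le2(2\pi)^d$.

After rescaling ξ by $\sqrt\ell$, these give a deterministic bound that has bounded integral and uniformly small tails. Hence $\sup q\le C$.

For fixed rescaled ξ, delete the cells touching the conditioning cells. This changes the characteristic function by $O(\ell^{-1/2})$ in mean. What remains is a centered 1-dependent sum, independent of $\mathcal G$. Its summands have bounded $p$-th moments, and its covariance is $(1+\delta)\ell I$ by (H3) and rotation invariance. The central limit theorem for such sums [13] and Fourier inversion give $\mathbb E\sup|q-q_0|=\delta$. Boundedness gives the $L^3$ statement. ∎

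Let $\psi\ge0$ be a $\mathcal G$-measurable function with integral $Z$, vanishing for $|z|>Y$. Lemma 2 and Hölder's inequality give
$$\mathbb E\psi(S)\le C\ell^{-d/2}\,\mathbb EZ,\qquad
\mathbb E\psi(S)=(2\pi\ell)^{-d/2}\Big(\mathbb EZ+\delta\,\|Z\|_{3/2}(1+\|Y\|_3)\Big).\tag{5}$$
This applies to $f(a,a')$, with $Z=U(a,a')$. It also applies to $U_2(\omega,\omega')$, with $Z=U(\omega)U(\omega')$. In both cases $Y$ is a sum of the relevant $Y_B$.

### One renormalization step

**Proposition 3.** *One can choose $K_1,\Lambda,K_2,K_3$ and $g_*>0$, in this order, so that the following holds. If the construction has reached level $k$ with (H1)–(H5) and all couplings at most $g_*$, it extends to level $k+1$ with (H1)–(H5), and*
$$\sigma_{k+1}^2=\Lambda\sigma_k^2\big(1+O(g^{1/2})\big),\qquad v_{k+1}=M_k^2v_k\big(1+O(g^{1/2})\big).\tag{6}$$
*Moreover, take a bounded number of $(k+1)$-cells. On the event that none is defective, the law of their variables under $P_{k+1}$ is $\Phi P_k$. Here Φ vanishes if a $k$-cell in them or at their terminals is defective, and*
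$$0\le\Phi\le1+O(g),\qquad \mathbb E_k|\Phi-1|=O(g).\tag{7}$$

*Proof.* **(i) The new interactions.** For touching $k$-cells $B,B'$, let $w_{BB'}$ be the product of $1-\chi$ over the pairs of $\mathcal P_{k+1}\setminus\mathcal P_k$ in $B\times B'$. Set it to zero if either cell is defective. Then $\mu_{k+1}\propto P_k\prod w_{BB'}$, and
$$\mathbb E_k(1-w_{BB'})=O(g).$$
For $k=0$ this is a Gaussian estimate. For $k\ge1$ the new pairs lie in non-touching $(k-1)$-cells. Use (H1), then (7) for the previous step, then smoothing at level $k-1$.

For a terminal $x$ of a $(k+1)$-cell, let $u_x$ now denote all variables of the $k$-cells at $x$. The edges involved form the new star. The $u_x$ are independent under $P_k$, with laws $\lambda_x$. Given them, the remaining variables of different $(k+1)$-cells are independent.

Let $W_x$ be the product of the $w_{BB'}$ with both cells at $x$. Each other factor lies in one $(k+1)$-cell $\hat B$. Let $W_{\hat B}$ be the product of those in $\hat B$.

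**(ii) Factorization.** Take $\Lambda\ge1000$. Let $B_1,\dots,B_\Lambda$ be the backbone cells of $\hat B$, and let $u,u'$ be the variables at its terminals. The *left collar* is the part of $\hat B$ on the side of $u$ after $B_{200}$ is removed. Let $W$ be the product of the factors of $W_{\hat B}$ inside it. Put $h(u)=\mathbb E[W\mid u]$ and $\bar h=\mathbb EW$. Define $W',h',\bar h'$ symmetrically on the right.

We claim that for any $F\in[0,1]$ depending only on cells beyond $B_{150}$,
$$\mathbb E[WF\mid u,u']\,h(\tilde u)-\mathbb E[WF\mid\tilde u,u']\,h(u)=O(g^{12}),\tag{8}$$
uniformly in $u,\tilde u,u'$.

To see this, expand both copies of $W$ by writing each factor as $1+(w-1)$. Each side becomes a sum over pairs $(I,J)$ of sets of factors. Consider the twelve cells $B_{10},B_{20},\dots,B_{120}$.

Suppose that one of them belongs to no factor of $I\cup J$, and take the first such cell. Both expectations split there into independent left and right parts. Exchanging the left parts of $I$ and $J$ is an involution that matches these terms on the two sides of (8). So they cancel.

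In every other term, each of the twelve cells belongs to a factor of $I$ or $J$. These twelve factors are independent of one another and of the boundary variables. Bounding the other factors by 1 gives $O(g^{12})$. The number of terms depends only on Λ and the generators, so (8) follows.

Average (8) over $\tilde u$, with $F=W_{\hat B}/W$ understood as the product of the remaining factors. Do the same on the right. This gives
$$\mathbb E[W_{\hat B}\mid u,u']=z_0\,h(u)h'(u')+O(g^{12}),\qquad z_0=\frac{\mathbb EW_{\hat B}}{\bar h\bar h'}=1+O(g).\tag{9}$$

**(iii) The new representation.** Write $h_{\hat B,x}$ for the collar function of $\hat B$ at $x$, and define
$$Q_{\hat B}=\frac{W_{\hat B}\,P_k(\,\cdot\mid u,u')}{z_0\,(h(u)+g^4)(h'(u')+g^4)},\qquad
\pi_x\propto W_x\prod_{\hat B\ni x}(h_{\hat B,x}+g^4)\,\lambda_x .$$
The product of these data is proportional to $\mu_{k+1}$. They are covariant and depend only on types. The normalizing constant of $\pi_x$ is $1+O(g)$.

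By (9), $t_{\hat B}\le1$, because $g^8$ dominates $O(g^{12})$. Also
$$P_{k+1}(\hat B\text{ defective})\le 2\!\int\!\Big[(h+g^4)(h'+g^4)-z_0^{-1}\mathbb E[W_{\hat B}\mid u,u']\Big]d\lambda_x\,d\lambda_y=O(g^4).\tag{10}$$
In the product that defines Φ the denominators cancel, so $\Phi\le1+O(g)$. By (10), $\mathbb E_k\Phi\ge1-O(g^4)$. This proves (7).

**(iv) Means.** By (7), (10) and Hölder's inequality,
$$\mathbb E_{k+1}X_{\hat B}\cdot X_{\hat B'}=\sum\mathbb E_kX_B\cdot X_{B'}+O(g^{1/2}),$$
where the sum is over backbone subcells. Next, $U(\hat A,\hat B)$ lies between $\sum U(\omega)-\sum U_2(\omega,\omega')$ and $\sum U(\omega)$. So (H5) gives
$$\mathbb E_{k+1}U(\hat A,\hat B)=\sum\mathbb E_kU(A,B)+O(g^{1/2}v).$$
Summing over the tree gives (6). In particular $g_{k+1}\ge g(1-O(g^{1/2}))$, and (10) gives (H1).

In these sums, a term that involves no subcell at a terminal is the same for all $(k+1)$-cells, since the data depend only on types. The other terms form a fraction at most $C_0/\Lambda$. For $\hat B\ne\hat B'$ there is at most one nonzero covariance. Hence the new errors in (H3) are at most $C_0g^{1/4}/\Lambda+O(g^{1/2})$. This proves (H3).

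**(v) Moments.** We use Rosenthal's inequality [14] for independent centered variables,
$$\mathbb E\Big|\sum\xi_i\Big|^p\le C_p\Big[\Big(\sum\mathbb E|\xi_i|^2\Big)^{p/2}+\sum\mathbb E|\xi_i|^p\Big].$$
Applied to the even and odd backbone cells, with (7), it gives $\|X_{\hat B}\|_p\le C_0(\Lambda^{1/2}+\Lambda^{1/p}K_1)$. This reproduces the bound on $X$ if $K_1$ and then Λ are large.

Without defects, $Y_{\hat B}\le\sum|X_B|+2\max Y_B$. So $\|Y_{\hat B}\|_p\le2M_kK_1+4M_k^{1/p}K_2+1$. Since $M_k^{1/p}\le\kappa\Lambda^{1/8}$, a large $K_2$ is reproduced.

Expand $(\sum U(\omega))^3$. Apart from a fraction $C_0/M_k$ of the terms, the three factors are independent. Its mean is therefore at most $2M_k^6v^3$, which completes (H4).

**(vi) Densities.** Bound $W_{\hat B}$ by $WW'$. Apply Lemma 2 to $B_{201},\dots,B_{\Lambda-200}$, conditioning on the collars and the two separating cells. The density $q$ depends only on the two end stars of this segment, which are independent of the collars. Hence $X_{\hat B}$ has, under $Q_{\hat B}$, a density at most
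$$z_0^{-1}(\Lambda-400)^{-d/2}\big((2\pi)^{-d/2}+\delta\big)\le\sigma_{k+1}^{-d}.$$
Here Λ is large in terms of $d$ and $K_1$ only. The Gaussian assigned to a defect obeys the same bound. This proves (H2).

**(vii) Double contacts.** By smoothing at the new level, (H5) needs proof only when $\hat A,\hat A'$ touch and $\hat B,\hat B'$ touch. Say $\hat A\ne\hat A'$. Bound $U_2$ by the sum over subcells. At most $C_0M_k$ terms touch in both copies, because $A$ and $A'$ must then lie at the common terminal. The mean is thus at most $2(18M_k^4+C_0M_kK_3)gv$. Since $g_{k+1}v_{k+1}\ge M_k^2gv/2$, a large $K_3$ is reproduced. ∎

## 4. Direct renormalization at one loop

The estimates (6) are too crude to give the flow. We now compare levels that are $m$ steps apart. A subscript $m$ marks constants that depend on $m$. We write $o(m)$ for a quantity whose ratio to $m$ tends to zero when first $g\to0$ and then $m\to\infty$, uniformly in $k,n,N,\chi$.

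**Lemma 4.** *Suppose that non-touching families of cells are independent. Let $F$ and $w_i=1-f_i\in[0,1]$ each depend on boundedly many cells, each cell entering boundedly many $w_i$. If $\mathbb Ef_i=O(g)$ and $\mathbb Ef_if_j=O(g^2)$ for $i\ne j$, then*
$$\frac{\mathbb E[F\prod w_i]}{\mathbb E\prod w_i}=\mathbb EF-\sum_i\mathrm{Cov}(F,f_i)+O(g^{4/3}\|F\|_3).$$

*Proof.* By the induction in the Lovász local lemma [15], adding one factor to any product of the $w_i$ multiplies its mean by $1-O(g)$. So tilting by such a product increases the mean of a nonnegative local function by a factor at most 2.

Center $F$. Let $\mathcal N$ index the factors touching the cells of $F$, and $\mathcal N'$ the further factors touching those of $\mathcal N$. Let $\tilde{\mathbb E}$ be tilted by all remaining factors. Write
$$\prod_{\mathcal N\cup\mathcal N'}w_i=1-\sum_{\mathcal N\cup\mathcal N'}f_i+\mathcal R,\qquad0\le\mathcal R\le\sum_{i<j}f_if_j .$$
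By independence, $\tilde{\mathbb E}F=0$. Likewise $\tilde{\mathbb E}Ff_i$ equals $\mathbb EFf_i$ on $\mathcal N$ and vanishes on $\mathcal N'$. Hölder's inequality bounds $\tilde{\mathbb E}|F|\mathcal R$ by $O(g^{4/3}\|F\|_3)$, and $\mathbb EFf_i$ by $O(g^{2/3}\|F\|_3)$. The denominator is $1-O(g)$. ∎

Let $k\ge2$ and $k<j\le k'=k+m+2$. The measure $\mu_j$ is $P_k$ weighted by factors of three kinds:

- the indicators that a cell is not defective;
- $1-f$ for non-touching $(k-1)$-cells with touching parents, where $f=0$ if a parent is defective;
- $1-f$ for non-touching $k$-cells whose $(j-1)$-cells touch.

Each $f_i$ has mean $O(g)$, as in step (i). We check the condition on $\mathbb Ef_if_j$. Defects cost $O_m(g^3)$. Off defects, use (7) twice and bound each $f_i$ by a sum over $(k-2)$-cells. We are left with $\mathbb E_{k-2}f(a,a')f(e,e')$ for two distinct pairs, each joined by a path of at least Λ cells. There are two cases.

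- The two paths differ in more than four cells. Then one of them, say the first, contains a cell that is not on the other and is not among $a,a',e,e'$. Smooth over it, and then over a cell of the second path that is not among these four. This gives $O(g^2)$ by (H4).
- The paths differ in at most four cells. After relabeling, $a$ is within bounded distance of $e$, and $a'$ of $e'$. These two groups are independent. Smoothing over a common middle cell leaves $U_2$, and (H5) gives $O(g^2)$.

Lemma 4 therefore applies. Applied to $P_j$ with the defect factors alone, it also compares $\mu_j$ with $P_j$. Subtracting the formulas for $j=k'$ and $j=k+2$, we get
$$\mathbb E_{k'}F-\mathbb E_{k+2}F=-\sum_{\{a,a'\}\in\mathcal A}\mathrm{Cov}_k\big(F,f(a,a')\big)+O_m(g^{4/3})\max_j\|F\|_{L^3(P_j)}.\tag{11}$$
Here $\mathcal A$ consists of the pairs of $k$-cells whose $(k+1)$-cells do not touch and whose $(k'-1)$-cells do. The function $F$ is any local observable, extended to defective configurations at each level. The same formula holds for two copies, with $\mathcal A$ taken in both.

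Put $s_k=\sigma_k^2\Lambda^{-k}$. Let $\tilde v_k$ be the average of $\mathbb E_{k+2}U(A,B)$ over pairs of $k$-cells, with $U=0$ if a $(k+2)$-cell containing $A$ or $B$ is defective. By (7), $\tilde v_k=v_k(1+O(g^{1/2}))$.

**Proposition 5.** *If steps $k,\dots,k+m-1$ are regular, then*
$$\log\frac{s_{k+m+2}}{s_{k+2}}=\big(cm+o(m)\big)g,\qquad
\log\frac{\tilde v_{k+m}}{\Lambda^{md/2}\,\tilde v_k}=-\big(\beta m+o(m)\big)g,\tag{12}$$
*where $c=\frac{j_0}2(2\pi)^{-d/2}\Sigma$ and $\beta=\frac{j_0}2(2\pi)^{-d/2}\Gamma$.*

*Proof.* Distances are now counted in $k$-cells. The volume bounds of Lemma 1 hold up to distance $O(\Lambda^{m+1})$, with constants independent of $m$.

**The elastic term.** Apply (11) to $X_{\hat B}\cdot X_{\hat B'}$ for touching backbone $k'$-cells, and sum. Non-touching pairs contribute to neither side: one of the two vectors is centered and independent of everything else in the term. So we must compute $\mathrm{Cov}_k(|X|^2,f)$ for $f=f(a,a')$. It vanishes unless $a$, $a'$ or the path between them touches the backbone.

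Let this path have ℓ cells, of which $\ell_1$ are on the backbone. Let $S_1$ and $S_2$ be the displacements along its backbone part and its remaining part. Call the longer part $S_+$ and the shorter $S_-$, with $\ell_+$ and $\ell_-$ cells. Where $f>0$ we have $|S_1+S_2|\le Y_a+Y_{a'}$, so $|S_1|$ and $|S_-|$ differ by at most $Y_a+Y_{a'}$. We apply Lemma 2 to $S_+$, including $S_-$ in the conditioning.

Expand $|X|^2$. Besides $|S_1|^2$, only $O(1)$ terms of the forms $X_B\cdot S_1$ and $X_B\cdot X_{B'}$, with $B,B'$ off the path, have nonzero covariance with $f$. By (5) and (H4) they contribute $O(g\ell^{(1-d)/2})$. So does replacing $|S_1|^2$ by $|S_-|^2$ in $\mathbb E|S_1|^2f$.

Deleting $O(1)$ cells makes $S_-$ independent of $U(a,a')$. Let ζ be Gaussian with covariance $\ell_-I$. Lemma 2 and the central limit theorem give
$$\mathbb E|S_-|^2f=g\,\ell_+^{-d/2}\Big(\mathbb E\big[|\zeta|^2q_0(\zeta/\sqrt{\ell_+})\big]+\delta\ell\Big)
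=g(2\pi\ell)^{-d/2}\Big(d\,\frac{\ell_+\ell_-}{\ell}+\delta\ell\Big).$$
We also have $\mathbb E|S_1|^2=d\ell_1+\delta\ell$, $\ \mathbb Ef=g(2\pi\ell)^{-d/2}(1+\delta)$ and $\ell_+\ell_-=\ell_1(\ell-\ell_1)$. Hence
$$-\mathrm{Cov}_k(|X|^2,f)=d\,g\,(2\pi)^{-d/2}\ell^{-d/2-1}\big(\ell_1^2+\delta\ell^2\big).$$

Sum over $\mathcal A$ and divide by $d\,n_k$. Each dyadic scale of ℓ gives an error $\delta g$, so the errors total $o(m)g$. The counting in Lemma 1 lets us replace $\mathcal A$ by the pairs inside one $(k+m)$-cell, at a cost $O(g)$. The main term is then $\frac12(2\pi)^{-d/2}\Sigma_{j_0m}\,g$. This proves the first formula.

**The excluded volume of small cells.** Apply (11) to $F=U(A,B)$ for $k$-cells $A,B$. Consider the pairs $\{a,a'\}$ in the copy of $A$; the other copy is treated alike. Only those for which $A$ touches $a$, $a'$ or the path between them contribute. There are $O(\ell^{d/2})$ of them at each dyadic scale ℓ.

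Among these, $O(\ell^{d/4})$ have $a$ or $a'$ touching $A$. Each gives $O(gv\ell^{-d/2})$ by (5), for a total of $O(gv)$ over all scales. For the others, $U(A,B)$ and $U(a,a')$ are independent. Formula (5), with $A$ removed from the path if necessary, gives a covariance $\delta\,gv\,\ell^{-d/2}$. Therefore
$$\mathbb E_{k'}U(A,B)=\mathbb E_{k+2}U(A,B)+o(m)\,gv.\tag{13}$$

**Multiple contacts.** For $(k+m)$-cells write $U(\hat A,\hat B)=\sum_\omega U(\omega)-\Omega$, the sum being over pairs of $k$-cells. Call $\{\omega,\omega'\}$ *good* if the distances $\ell(A,A')$ and $\ell(B,B')$ are both at least a large fixed $\ell_0$. Writing $f_\omega=f(A,B+z)$, we have
$$\sum_{\rm good}\int f_\omega f_{\omega'}\Big(1-\sum_{\omega''\ne\omega,\omega'}f_{\omega''}\Big)dz\;\le\;\Omega\;\le\sum_{\{\omega,\omega'\}}U_2(\omega,\omega').\tag{14}$$
Indeed, at fixed $z$ the integrand of Ω is the mean of $(\mathsf n-1)_+$, where $\mathsf n$ counts independent events of probabilities $f_\omega$. Now use $\mathbf 1_{\mathsf n=2}\le(\mathsf n-1)_+\le\binom{\mathsf n}2$.

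By (5), a good pair with distances $\ell,\ell'$ has
$$\mathbb E_kU_2=(1+\delta)\,gv\,\big(2\pi(\ell+\ell')\big)^{-d/2}.$$
By (5), (H5) and the volume bound, the other pairs total at most $C(\ell_0)\Lambda^{md/2}gv$.

In a triple term, a cell between $A$ and $A'$, other than $A''$, separates one of $A,A'$ from the other two cells. Say it separates $A'$. Smoothing over it bounds the mean of the term by
$$2\|U(\omega')\|_3\,\|U_2(\omega,\omega'')\|_{3/2}=O(g^{3/2}v).$$
Here we interpolated between (H5) and $\|U_2\|_3\le3v$.

It remains to pass from $P_k$ to $P_{k'}$. Iterating (7) gives a density $\Phi\le1+O_m(g)$ in each copy. This suffices for the upper bounds. For a good pair, let Φ belong to one copy and smooth in the other. Then
$$\mathbb E_k\big[U_2\,(1-\Phi)_+\big]\le2(3v)^2\,\|(1-\Phi)_+\|_3=O_m(g^{1/3})\,gv .$$
So the lower bound survives as well. Since $\ell_0$ is arbitrary, (14) yields
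$$\mathbb E_{k'}\Omega=\Lambda^{md/2}\,gv\,\Big(\tfrac12(2\pi)^{-d/2}\Gamma_{j_0m}+o(m)\Big).$$
Average over $\hat A,\hat B$ and use (13). This proves the second formula. ∎

## 5. Scaling for large self-avoiding networks

We now prove the Theorem. Put
$$\tilde g_k=\tilde v_k\,(s_{k+2}\Lambda^k)^{-d/2}=g_k\big(1+O(g_k^{1/2})\big).$$
Cut the steps from $k=2$ onward into windows of length $m$. For large $N$, a window contains at most one exceptional step. In a regular window, (12) gives
$$\log(\tilde g_{k+m}/\tilde g_k)=-\big((\beta+\tfrac d2c)\,m+o(m)\big)\,g_k .\tag{15}$$
In an exceptional window, (6) shows that $\log\tilde g$ increases by $2\log\kappa+O_m(g^{1/2})$, while $\log s$ changes by $O_m(g^{1/2})$.

**The coupling stays small.** First fix $m$ large and then $b_0$ small. By (15), each regular window increases $1/\tilde g$ by an amount between $m/C$ and $Cm$. There are of order $N/m$ regular windows before the first exceptional step, and between any two consecutive ones. So $\tilde g$ decreases until the first exceptional window. From then on $g_k\le C/N$.

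For large $N$, Proposition 3 therefore applies at every level. This includes the boundedly many levels left over at the top of the tree. During one period $1/\tilde g$ gains at most $CN$, and it is then divided by at least κ. Hence $g_k$ is bounded below, uniformly in $k$ and $n$.

**The sum rule.** The measures $P_k$ do not depend on $m$. After the first exceptional step we may therefore use windows of a new length $m$, as large as we wish, provided that $N$ is large enough. This does not affect $b_0$.

Let Θ be the sum of $mg_k$ over the regular windows. Let $J=n/N+O(1)$ be the number of exceptional windows. For the last level $k$, adding up the changes gives
$$O(1)=2J\log\kappa-(\beta+\tfrac d2c+\eta_1)\,\Theta+\eta_2J,\qquad
\log s_k=(c+\eta_3)\,\Theta+\eta_4J+O(1).$$
The terms $O(1)$ may depend on $N$ and $b$, but not on $n$. The $\eta_i$ are as small as we wish if $m$ and then $N$ are large. Eliminating Θ and using $\rho=2\beta/c$, we obtain
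$$\log s_k=\Big(\frac{4\log\kappa}{d+\rho}+\eta_5\Big)\frac nN+O(1),\tag{16}$$
with $\eta_5$ equally small.

**The size of the network.** Choose $k$ with $1\le n/j_0-k<2$. Then $T_n$ consists of a bounded number of $k$-cells, and at least Λ of them. The full measure μ is $P_k$ weighted by a function with values in $[0,1]$. Its mean is $1-O(g_k)$, by step (i) for touching cells and by smoothing for the others. Hence $\mu\le2P_k$, and (H4) gives $R_n\le C\sigma_k$.

At least half of all pairs of beads lie in non-touching cells. For such a pair, (H2) shows that $\vec r_e-\vec r_{e'}$ has a density at most $4\sigma_k^{-d}$ under μ. Hence $R_n\ge\sigma_k/C$, and so $R_n^2\asymp s_kL^n$.

Finally, $(2-D)\log\mathcal L_n=n\log L+O(1)$. With (16) this gives
$$\frac{\log R_n}{\log\mathcal L_n}=(2-D)\Big[\frac12+\frac1{N\log L}\Big(\frac{2\log\kappa}{d+\rho}+\frac{\eta_5}2\Big)\Big]+O(1/n).$$
By (1), this is (3). ∎

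## 6. Conclusion

For these networks the one-loop ε-expansion describes the Gibbs measure itself, uniformly in the size of the network. The two divergent contractions of the perturbative theory [1,5] reappear in (12). One is the renormalization of the elastic energy. The other is the correction of the excluded volume by double contacts. All other contributions are controlled without summing a perturbation series.

The result has definite limits. It determines $\nu^-$ and $\nu^+$ up to $o(\epsilon)$, and does not prove that they coincide. For $d>4$ the constant ρ is that of the tree, and we do not identify it with the analytically continued coefficient of Euclidean manifolds. Higher orders, the configuration exponent γ, networks with loops and the case $D=2$ are not treated.

## References

1. F. David, *Self-avoiding polymerized membranes*, cond-mat/9509096.
2. M. E. Cates, J. Physique **46** (1985) 1059.
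3. M. Kardar and D. R. Nelson, Phys. Rev. Lett. **58** (1987) 1289.
4. J. A. Aronovitz and T. C. Lubensky, Europhys. Lett. **4** (1987) 395.
5. F. David, B. Duplantier and E. Guitter, cond-mat/9307059 and cond-mat/9702136.
6. K. J. Wiese and F. David, Nucl. Phys. B **487** (1997) 529.
7. P. K. Mitter and B. Scoppola, *Renormalization group approach to interacting polymerised manifolds*, hep-th/9812243.
8. C. Mueller and E. Neuman, *The effective radius of self repelling elastic manifolds*, J. Stat. Phys. (2023).
9. R. Bauerschmidt, D. C. Brydges and G. Slade, Commun. Math. Phys. **337** (2015) 817.
10. G. Slade, Commun. Math. Phys. **358** (2018) 343.
11. T. Kennedy and S. Rychkov, *Tensor RG approach to high-temperature fixed point*, arXiv:2107.11464.
12. J. des Cloizeaux, J. Physique **42** (1981) 635.
13. K. N. Berk, Ann. Probab. **1** (1973) 352.
14. H. P. Rosenthal, Israel J. Math. **8** (1970) 273.
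15. N. Alon and J. H. Spencer, *The Probabilistic Method* (Wiley), Chapter 5.
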